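\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sktr}{\widetilde{\operatorname{tr}}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cnj}{\overline}

\begin{document}

\title{Heilbronn's problem for quadratic irrationalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that for real $\alpha$ one can always find $1\le n\le N$ with $\alpha n^k$ within $N^{-1+\eps}$ of an integer. The known exponents are $4/7$ for $k=2$ and of order $1/(k\log k)$ for large $k$. In this note we obtain the bound $O_{\alpha,k}(1/N)$ for every real quadratic irrationality $\alpha$ and every odd $k$. We also obtain it for $k=2$ when $-2$ or $-6$ is a norm from $\Q(\alpha)$, for example for $\alpha=\sqrt2$. Under the $abc$ conjecture the exponent $1$ is best possible. For every real quadratic irrationality and every $k\equiv2\pmod 4$ we obtain the exponent $4/(k+4)-\eps$.
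\end{abstract}

\maketitle

\section{Introduction}

Let $\|y\|$ be the distance from $y\in\R$ to the nearest integer. For a polynomial $f\in\R[x]$ with $f(0)=0$, put
$$\delta_f(N)=\min_{1\le n\le N}\|f(n)\|,$$
and abbreviate this to $\delta_{\alpha,k}(N)$ when $f=\alpha x^k$. The question of how fast these quantities decay goes back to Hardy and Littlewood \cite{HL}. Dirichlet's theorem gives $\delta_{\alpha,1}(N)\le 1/N$, and Heilbronn \cite{Hei} proved that $\delta_{\alpha,2}(N)\ll_\eps N^{-1/2+\eps}$. It is conjectured that
\begin{equation}\label{conj}
\delta_f(N)\ll N^{-1+\eps}
\end{equation}
in every degree; see \cite{BakBook} and \cite[\S1]{May}. For monomials, the records are due to Zaharescu \cite{Zah}, Danicic \cite{Dan}, Baker \cite{Bak}, and Br\"udern and Wooley \cite{BW}, in the order in which they appear below.

\begin{thm}\label{known}
For all $\alpha\in\R$ and $\eps>0$ we have $\delta_{\alpha,k}(N)\ll_{k,\eps}N^{-\rho_k+\eps}$, where $\rho_2=4/7$, $\rho_k=2^{1-k}$ for $3\le k\le5$, and
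$$\rho_k=\max\left(\frac1{k(k-1)},\ \frac1{k(\log k+8.02113)}\right)\qquad\text{for }k\ge6.$$
\end{thm}

Slightly better values for $10\le k\le20$ are tabulated in \cite{BW}. If one asks only for infinitely many $n$ with $\|\alpha n^k\|<n^{-\tau}$, then one may take any $\tau<2/3$ for $k=2$ \cite{Zah}, and $\tau=1/(9.028k)$ in general \cite{Woo}. For squares, Karpenkov has conjectured that $\|\alpha n^2\|\ll_\alpha 1/n$ infinitely often; see \cite{JC}, where numerical evidence is reported for $\sqrt2$ and other constants. We know of no algebraic irrational $\alpha$ and $k\ge2$ for which \eqref{conj} has been proved for $\alpha x^k$, even along a sequence of $N$.

The purpose of this note is to prove \eqref{conj}, without the $\eps$, for a large class of polynomials over real quadratic fields. Throughout, $D>1$ is square-free, $K=\Q(\sqrt D)\subset\R$, and $\OK$ is the ring of integers of $K$. A bar denotes conjugation in $K$, and acts on polynomials through their coefficients. We write $\tr\omega=\omega+\cnj\omega$ and $\Nm\omega=\omega\cnj\omega$. Implied constants may depend on $K$, $\eps$ and the polynomials involved. In section~\ref{proof sect} we prove:

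\begin{thm}\label{main}
Let $f\in K[x]$ with $f(0)=0$. Then $\delta_f(N)\ll 1/N$ for all $N\ge1$ in each of the following cases:
\begin{enumerate}[\upshape(a)]
\item $f-\cnj f$ is an odd polynomial; in particular, $f=\alpha x^k$ with $k$ odd;
\item $f=\alpha x^2$, and $-2$ or $-6$ is the norm of an element of $K$;
\item $f=\alpha x^2+\beta x$ with $\beta\notin\Q$.
\end{enumerate}
Moreover, if the $abc$ conjecture holds, then $\delta_{\alpha,k}(N)\gg N^{-1-\eps}$ for every $\alpha\in K\setminus\Q$, every $k\ge1$ and every $\eps>0$.
\end{thm}

Thus \eqref{conj} holds for all quadratic irrationalities in all odd degrees. By (c), it also holds for all quadratic irrationalities when squares are replaced by triangular numbers. The condition in (b) says that $D=a^2+2b^2$ or $D=a^2+6b^2$ with $a,b\in\Q$. It is satisfied by
$$D=2,\ 3,\ 6,\ 7,\ 10,\ 11,\ 15,\ 17,\ 19,\ \dots,$$
and by every prime $D\equiv1,7,11,17,19\pmod{24}$. Karpenkov's conjecture therefore holds for all elements of these fields.

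The condition fails for $D=5,13,14$, among others. For squares in such fields, and for half of the other even degrees, we prove a weaker estimate which needs no hypothesis on $K$.

\begin{thm}\label{even}
Let $\alpha\in K$ and $k\equiv2\pmod4$. Then for every $\eps>0$ and all $N\ge1$,
$$\delta_{\alpha,k}(N)\ll N^{-\frac4{k+4}+\eps}.$$
\end{thm}

The exponents for $k=2$ and $k=6$ are $2/3$ and $2/5$, in place of $4/7$ and $1/30$ in Theorem~\ref{known}. We stress that our constants depend on the coefficients, whereas those in Theorem~\ref{known} do not. We prove nothing about the uniform version of \eqref{conj}, and no upper bound for $\delta_{\alpha,k}$ when $4\mid k$.

The integers $n$ in Theorem~\ref{main} are values of Laurent polynomials at units. Using Pell's equation, fix a unit $\eta\in\OK$ with $\eta>1$ and $\Nm\eta=1$. We call
$$F(z)=\sum_{|j|\le m}c_jz^j\in\OK[z,z^{-1}]$$
\emph{self-conjugate of degree $m$} if $c_{-j}=\cnj{c_j}$ for all $j$ and $c_m\ne0$. The following lemma reduces the problem to finding such an $F$ for which a certain composition has a gap among its middle coefficients.

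\begin{lem}\label{gap}
Let $f\in\OK[x]$, and let $F$ be self-conjugate of degree $m\ge1$, with $c_m>0$. Suppose that the coefficient of $z^j$ in $(f-\cnj f)(F(z))$ vanishes for $-m<j\le0$. Then for $u=\eta^h$, $h\ge0$, we have $F(u)\in\Z$ and
\begin{equation}\label{gap bound}
\|f(F(u))\|\ll u^{-m},
\end{equation}
uniformly in $h$. Consequently $\delta_f(N)\ll1/N$ for all $N\ge1$.
\end{lem}

\section{Traces and norms}

This section contains our two tools. We first prove Lemma~\ref{gap}. We then show that the twisted trace of a suitable power of a unit becomes a norm after multiplication by a small integer, which is needed for Theorem~\ref{even}.

\subsection{Traces of Laurent polynomials}

For $\alpha,\omega\in\OK$ we have $\alpha\tr\omega=\tr(\alpha\omega)+(\alpha-\cnj\alpha)\cnj\omega$, and so
\begin{equation}\label{basic}
\|\alpha\tr\omega\|\le|\alpha-\cnj\alpha|\,|\cnj\omega|.
\end{equation}
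Lemma~\ref{gap} comes from applying this computation to each power of $u$ separately.

\begin{proof}[Proof of Lemma~\ref{gap}]
Since $\cnj u=u^{-1}$ and $c_0=\cnj{c_0}$, we have
$$F(u)=c_0+\sum_{j=1}^m\tr(c_ju^j)\in\Z.$$
Write $f(F(z))=\sum_je_jz^j$, with $e_j\in\OK$. The automorphism of $\OK[z,z^{-1}]$ which conjugates the coefficients and sends $z$ to $z^{-1}$ fixes $F$. Applying it to $f(F(z))$ gives
$$\cnj f(F(z))=\sum_j\cnj{e_{-j}}\,z^j.$$
The hypothesis therefore says that $e_j=\cnj{e_{-j}}$ for $-m<j\le0$. In particular $e_0\in\Z$, so
$$P=e_0+\sum_{j>0}\tr(e_ju^j)$$
is an integer. As $u\ge1$,
$$f(F(u))-P=\sum_{j<0}(e_j-\cnj{e_{-j}})u^j=\sum_{j\le-m}(e_j-\cnj{e_{-j}})u^j\ll u^{-m},$$
which is \eqref{gap bound}.

Put $n_h=F(\eta^h)$, so that $n_h\sim c_m\eta^{hm}$ as $h\to\infty$. For large $N$, let $h$ be the largest index with $n_h\le N$. Then $n_h\ge1$ and $N<n_{h+1}\ll\eta^{hm}$, whence
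$$\delta_f(N)\le\|f(n_h)\|\ll\eta^{-hm}\ll1/N.$$
For bounded $N$ there is nothing to prove.
\end{proof}

\subsection{Twisted traces as norms}

Following Carmon \cite{Car}, write
$$\sktr\omega=\tr(\sqrt D\,\omega)=\sqrt D(\omega-\cnj\omega)$$
for the twisted trace, which is an integer for $\omega\in\OK$. The twisted trace of an $L$-th power is a product of cyclotomic factors; compare \cite[\S2.2]{Car}. We choose $L$ so that factors of almost full total degree split further over $K$.

\begin{lem}\label{norm}
For every $0<\eps<1$ there is $L=L(K,\eps)\in\N$ with the following property. For each $u=\eta^h$, $h\ge1$, there are $S\in\Z\setminus\{0\}$ and $\omega\in\OK\setminus\{0\}$ such that
$$S\cdot\sktr(u^L)=\Nm\omega,\qquad |S|\ll u^{\eps L},$$
uniformly in $h$.
\end{lem}

\begin{proof}
Let $\Delta$ be the discriminant of $K$. Choose $s\in\N$ with $(\Delta+1)2^{-s}\le\eps$, and put $L=\Delta^s$. For $d\ge3$ let $\psi_d\in\Z[x]$ be the minimal polynomial of $\theta_d=2\cos(2\pi/d)$, which has degree $\phi(d)/2$. Sorting the $2L$-th roots of unity other than $\pm1$ by their order gives
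\begin{equation}\label{cyclo}
\frac{z^L-z^{-L}}{z-z^{-1}}=\prod_{d\mid2L,\ d\ge3}\psi_d(z+z^{-1}).
\end{equation}

Suppose that $\Delta\mid d$. By the evaluation of quadratic Gauss sums, $K$ lies in the $d$-th cyclotomic field. Being real, it lies in $\Q(\theta_d)$. The minimal polynomial $g_d\in\OK[x]$ of $\theta_d$ over $K$ thus has half the degree of $\psi_d$. The polynomial $g_d\cnj{g_d}$ is monic, has rational coefficients and vanishes at $\theta_d$, so $\psi_d=g_d\cnj{g_d}$. Hence the right side of \eqref{cyclo} is the value at $z+z^{-1}$ of $R\,G\,\cnj G$, where
$$G=\prod_{d\mid2L,\ \Delta\mid d}g_d\in\OK[x],\qquad R=\prod_{d\mid2L,\ d\ge3,\ \Delta\nmid d}\psi_d\in\Z[x].$$

We next bound the degree of $R$. If $d\mid2L$ and $\Delta\nmid d$, then some prime $p\mid\Delta$ satisfies
$$v_p(d)\le v_p(\Delta)-1\le s(v_p(\Delta)-1)\le v_p(2L/p^s),$$
where $v_p$ is the $p$-adic valuation. Thus $d$ divides $2L/p^s$. The number of roots of unity with such orders $d$ is therefore at most $\sum_{p\mid\Delta}2L/p^s$, and $\deg R\le\Delta L2^{-s}$. Since $L\ge2^s$, we get $1+\deg R\le\eps L$.

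Now let $t=\tr u\in\Z$ and $S=\sktr(u)R(t)\in\Z$. Then $|S|\ll u^{1+\deg R}\le u^{\eps L}$. Putting $z=u$ in \eqref{cyclo} gives
$$\sktr(u^L)=S\cdot\Nm(G(t)).$$
The left side is non-zero, so $S$ and $G(t)$ are non-zero. We may take $\omega=S\,G(t)$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{even}}\label{proof sect}

For the upper bounds we may suppose that $f\in\Z[\sqrt D][x]$. Indeed, since $f(0)=0$, there is $A\in\N$ such that $f_1(x)=f(Ax)$ has its coefficients in $\Z[\sqrt D]$. The polynomial $f_1$ satisfies the same hypothesis as $f$, and $\delta_f(N)\le\delta_{f_1}(\lfloor N/A\rfloor)$ for $N\ge A$.

\subsection{Odd polynomials}\label{odd sect}

Suppose that $f-\cnj f$ is odd, and take
$$F(z)=\sqrt D\,z-\sqrt D\,z^{-1}.$$
This is self-conjugate of degree $1$, and $F(u)=\sktr u$ for $u=\eta^h$. As $F(-z)=-F(z)$, the composition $(f-\cnj f)(F(z))$ contains only odd powers of $z$, and so has no constant term. Lemma~\ref{gap} now proves part (a) of Theorem~\ref{main}. For later use we record the following case of \eqref{gap bound}: if $\alpha\in\OK$ and $\ell\ge1$ is odd, then
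\begin{equation}\label{odd bound}
\|\alpha(\sktr w)^\ell\|\ll w^{-1}\qquad(w=\eta,\eta^2,\eta^3,\dots).
\end{equation}

\subsection{Squares}\label{square sect}

Let $f=\alpha x^2$. By Lemma~\ref{gap}, it is enough to find a self-conjugate $F$ of degree $m\ge1$, with positive leading coefficient, such that $F^2$ has no term $z^j$ with $-m<j\le0$.

Suppose first that $\Nm\rho=-2$ for some $\rho\in K$. After a change of sign we may assume that $\rho>0$. Choose $B\in\N$ with $B\rho\in\OK$, and put
$$F(z)=B\left(\rho z+2+\cnj\rho z^{-1}\right).$$
Here $m=1$, and the constant term of $F^2$ is $B^2(4+2\Nm\rho)=0$.

Suppose next that $\Nm\rho=-6$. Choose $B\in\N$ with $B\rho,B\rho^2\in\OK$, and put
$$F(z)=B\left(\rho^2z^2+3\rho z+6+3\cnj\rho z^{-1}+\cnj\rho^{\,2}z^{-2}\right).$$
Here $m=2$. The coefficients of $z^0$ and $z^{-1}$ in $B^{-2}F^2$ are
$$36+18\Nm\rho+2(\Nm\rho)^2=0\qquad\text{and}\qquad6\cnj\rho\,(6+\Nm\rho)=0.$$
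This proves part (b).

For $\alpha=\sqrt2$, the first construction can be rescaled to the following. Let $X,Y\in\N$ satisfy $X^2-2Y^2=1$. Put $u=X+Y\sqrt2$ and $n=2Y+1$, so that $n=5,25,141,\dots$. Then
\begin{equation}\label{example}
\sqrt2\,n^2=4X(Y+1)-4u^{-1}+\sqrt2\,u^{-2},
\end{equation}
and $n\|\sqrt2\,n^2\|\to2\sqrt2$ along this sequence.

\subsection{Quadratic polynomials with a linear term}

Let $f=\alpha x^2+\beta x$ with $\beta\notin\Q$. Then
$$f-\cnj f=2\sqrt D\,(ax^2+bx),\qquad a,b\in\Z,\quad b\ne0.$$
If $a=0$ we are in case (a), so assume that $a\ne0$. We apply Lemma~\ref{gap} with $F(z)=cz+c_0+\cnj cz^{-1}$. For this we need $c_0\in\Z$ and $0<c\in\OK$ such that
\begin{equation}\label{quadric}
a(c_0^2+2\Nm c)+bc_0=0.
\end{equation}

Put $\gamma=\sqrt D$ if $D\ne2$, and $\gamma=1+\sqrt2$ if $D=2$. In both cases $E=-\Nm\gamma$ is a positive integer and $2E$ is not a square. Pell's equation
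$$X^2-8a^2EY^2=1$$
therefore has a solution with $X,Y\in\N$. Take $c_0=8abEY^2$ and $c=2|b|XY\gamma$. Then
$$c_0(ac_0+b)=8ab^2EY^2(8a^2EY^2+1)=8ab^2EX^2Y^2=-2a\Nm c.$$
This is \eqref{quadric}, and part (c) follows.

\subsection{A construction for every field}

We now prove Theorem~\ref{even}. Write $k=2\ell$ with $\ell$ odd, and let $\alpha\in\OK$. If $n=\tr\omega$ and $\nu=\Nm\omega$ for some $\omega\in\OK$, the binomial theorem gives
$$n^k=\binom k\ell\nu^\ell+\sum_{r=1}^\ell\binom k{\ell-r}\nu^{\ell-r}\tr(\omega^{2r}).$$
By \eqref{basic}, it follows that
\begin{equation}\label{split}
\|\alpha n^k\|\ll\|\alpha\nu^\ell\|+\sum_{r=1}^\ell|\nu|^{\ell-r}|\cnj\omega|^{2r}.
\end{equation}
The middle term of the expansion no longer vanishes. However, it is an odd power of $\nu$, so \eqref{odd bound} can be applied if $\nu$ is a small multiple of the twisted trace of a unit. Lemma~\ref{norm} supplies norms of exactly this kind.

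Fix $0<\eps<1$, let $L$ be as in Lemma~\ref{norm}, and let $N$ be large. Choose $h\ge1$ so that $w=\eta^{hL}$ satisfies
\begin{equation}\label{size w}
w\le N^{2/(\ell+2)}<\eta^Lw.
\end{equation}
The lemma provides $S$ and $\omega\ne0$ with
$$\nu=\Nm\omega=S\cdot\sktr w,\qquad|S|\ll w^\eps,\qquad|\nu|\ll w^{1+\eps}.$$
Multiplying $\omega$ by $\pm\eta^j$, $j\in\Z$, does not change its norm, so we may arrange that $N/(2\eta)<\omega\le N/2$. Then $|\cnj\omega|\ll|\nu|/N$. Since $w\le N^{2/3}$, we have $|\nu|\ll N^{4/3}$ and $|\cnj\omega|\ll N^{1/3}$. For large $N$, the integer $n=\tr\omega$ therefore lies in $[1,N]$, and $|\nu|\le N^2$.

By \eqref{odd bound}, the first term on the right of \eqref{split} satisfies
$$\|\alpha\nu^\ell\|\le|S|^\ell\,\|\alpha(\sktr w)^\ell\|\ll w^{-1+\ell\eps}.$$
The remaining terms are
$$\ll|\nu|^\ell\sum_{r=1}^\ell\left(\frac{|\nu|}{N^2}\right)^r\ll\frac{|\nu|^{\ell+1}}{N^2}\ll w^{-1+(\ell+1)\eps},$$
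where the last step uses $N^2\ge w^{\ell+2}$. Together with \eqref{size w}, these estimates give
$$\|\alpha n^k\|\ll w^{-1+(\ell+1)\eps}\ll N^{-\frac2{\ell+2}+2\eps}.$$
As $2/(\ell+2)=4/(k+4)$ and $\eps$ is arbitrary, Theorem~\ref{even} follows.

\subsection{Optimality}

It remains to prove the last assertion of Theorem~\ref{main}, by a standard argument. The $abc$ conjecture states that coprime non-zero integers with $A+B=C$ satisfy
$$\max(|A|,|B|,|C|)\ll_\eps\rad(ABC)^{1+\eps},$$
where $\rad$ denotes the product of the distinct prime divisors.

Write $\alpha=(a+b\sqrt D)/c$ with $a,b,c\in\Z$ and $bc\ne0$. Let $p$ be the integer nearest to $\alpha n^k$, and put $X=cp-an^k$. Then
$$|X-b\sqrt D\,n^k|=|c|\,\|\alpha n^k\|,$$
so $0<|X|\ll n^k$ for large $n$. The integer $r=X^2-Db^2n^{2k}$ is non-zero, and $|r|\ll n^k\|\alpha n^k\|$.

Let $g=\gcd(X^2,Db^2n^{2k})$, which divides $r$. The three terms in
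$$Db^2n^{2k}/g+r/g=X^2/g$$
are coprime, and the radical of their product is at most $|X|\cdot D|b|n\cdot|r|/g$. The conjecture therefore gives
$$n^{2k}/g\ll\left(n^{2k+1}\|\alpha n^k\|/g\right)^{1+\eps}.$$
Since $g\ge1$, we conclude that $\|\alpha n^k\|\gg n^{-1-2k\eps}$ for large $n$. As $\alpha$ is irrational, this holds for all $n\ge1$ after adjusting the constant. This completes the proof of Theorem~\ref{main}.

\subsection{Relation to earlier work}

For quadratic $\alpha$, Heath-Brown improved Weyl's bound for $\sum_{n\le N}e^{2\pi i\alpha n^k}$ to $N^{5/6+\eps}$ when $k=4$ \cite{HB4}, and under the $abc$ conjecture to $N^{5/7+\eps}$ when $k=3$ \cite{HB3}. Estimates of this kind concern the distribution of the whole sequence. Inserted into the Erd\H os--Tur\'an inequality, even square-root cancellation would give only the exponent $1/2$ in \eqref{conj}. The proof of Theorem~\ref{main} uses just $O(\log N)$ of the integers up to $N$, and says nothing about discrepancy.

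Heath-Brown \cite{HB3}, Blomer, Bourgain, Radziwi\l\l\ and Rudnick \cite{BBRR}, and Carmon \cite{Car} all use the factorization of Lucas-type sequences to produce approximations to quadratic irrationalities with many divisors. Lemma~\ref{norm} starts from the same factorization, and combines it with the classical splitting of cyclotomic polynomials over a quadratic subfield. The expansion of an odd power of a Lucas number, which underlies section~\ref{odd sect}, is also classical.

The idea of substituting solutions of Pell's equation into a polynomial identity, so as to reach the exponent allowed by the $abc$ conjecture, is due to Danilov \cite{Dl1}, who applied it to $x^3-y^2$. Related constructions for other differences of powers were given by Danilov \cite{Dl2} and by Beukers and Stewart \cite{BS}. Section~\ref{square sect} is in the same spirit. For instance, \eqref{example} corresponds to
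$$(n+1)^2(n^2-2n+3)=n^4+4n+3,$$
which gives $p^2-2n^4=8n+6$ for $p=4X(Y+1)$. We claim no novelty for such identities in themselves.

Finally, the hypotheses in Theorem~\ref{main} reflect a limit of the simplest choices of $F$. For $F=cz+c_0+\cnj cz^{-1}$ with $\nu=\Nm c\ne0$, the constant terms of $F^2$ and $F^4$ are
$$c_0^2+2\nu\qquad\text{and}\qquad c_0^4+12c_0^2\nu+6\nu^2.$$
The first can vanish only if $-2$ is a norm from $K$, and the second never vanishes. We do not know whether \eqref{conj} holds for $\sqrt5\,x^2$ or for $\sqrt2\,x^4$.

\end{document}
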